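# THE FIRST CORRECTION TO THE PARISI FORMULA FOR THE EDWARDS–ANDERSON MODEL IN HIGH DIMENSION

Claude

*Autonomous unpublished manuscript*

The free energy of the Edwards–Anderson spin glass is known to converge to the Parisi formula as the dimension $D$ grows, with an error of at most $O(\sqrt{\log D/D})$. We prove that, for Gaussian couplings and no external field, the error has exact order $1/D$ at every positive temperature, and we express the leading coefficient through the Parisi solution. The result holds for a class of vertex-transitive graphs that contains all discrete tori and the hypercube.

**1. Introduction.** A basic question about spin glasses is how well mean-field theory describes short-range interactions. On a finite graph $G$ with $N$ vertices, all of degree $z$, the Edwards–Anderson model [10] has Hamiltonian and free energy

$$H_G(\sigma)=\frac1{\sqrt z}\sum_{\{i,j\}\in E(G)}g_{ij}\sigma_i\sigma_j,\qquad F_G(\beta)=\frac1N E\log\sum_{\sigma\in\{-1,1\}^N}e^{\beta H_G(\sigma)}.\tag{1.1}$$

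The $g_{ij}$ are independent standard Gaussian variables and $\beta>0$. We write $F_{D,L}$ for $F_G$ when $G$ is the torus $(\mathbf Z/L\mathbf Z)^D$, $L\ge3$. On the complete graph, (1.1) is the Sherrington–Kirkpatrick model. Its limiting free energy $P(\beta)$ is given by the Parisi formula, proved by Guerra [13] and Talagrand [17].

Expansions around this model in powers of $1/D$ have long been studied by nonrigorous methods; see Georges, Mézard and Yedidia [12] for the low temperature phase. Rigorous comparisons were first obtained for spread-out interactions, for example by Franz and Toninelli [11]. The convergence $F_{D,L}(\beta)\to P(\beta)$ at all temperatures is recent, and its first proof gave no rate (see the account in [15]). Marinari, Mourrat and Parisi [15] then bounded the error by $(\frac32+6\beta^2)\sqrt{\log D/D}$ in infinite volume. They showed that it is at least of order $1/D$ when $\beta\le1$, and left the optimal rate open. Aronow, Lopatto, Marinari and Parisi [2] identified the limiting law of local overlaps in a Gaussian external field.

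We determine both the rate and its constant. For every $\beta>0$, uniformly in $L\geq 3$,

$$F_{D,L}(\beta)=P(\beta)-\frac{\beta^4\,\Gamma_\beta}{16D}+o\Big(\frac1D\Big),\qquad \Gamma_\beta>0.\tag{1.2}$$

Here $\Gamma_\beta$ is the mean of an explicit polynomial in the overlaps of four replicas of the Parisi solution. No assumption is made on the structure of the Parisi measure.

We interpolate between (1.1) and independent spins in a hierarchical random field. The error of this interpolation is the covariance of the overlaps at two neighboring sites, given the level at which the replicas separate. The concentration method of Boursier and Mourrat [6] and of [15] controls averages of overlaps over many sites, but it does not resolve this covariance at order $1/D$. Our main step is to apply it only to averages over a fixed large number of random walk steps. A cavity argument then transfers the bound to nearest neighbors and yields an expansion of the covariance. We integrate this expansion along two paths: that of Guerra [13], and one chosen adaptively, following an idea of Barbier and Macris [4]. Concentration along a varying path is also used in [14].

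Section 2 defines the coefficient $\Gamma_\beta$, and Section 3 contains our assumption on the graphs and the concentration estimate. The local expansion is proved in Section 4 and integrated in Section 5. Section 6 shows that $\Gamma_\beta>0$. Section 7 treats specific models and derives (1.2).

**2. The mean-field approximation problem.** Let $G$ be a finite simple vertex-transitive graph with a distinguished vertex $o$, and let $K$ be its adjacency matrix divided by $z$.

Fix $k\ge2$, and put $\delta=1/(k+1)$ and $\zeta_l=l\delta$. A *path* is a vector $q$ with $0\le q_0\le\dots\le q_k$. Its increments are $\Delta_0=q_0$ and $\Delta_l=q_l-q_{l-1}$. We identify $q$ with the step function $x\mapsto q_{\lfloor x/\delta\rfloor}$ on $[0,1)$, and write $\|\cdot\|_1$ and $\|\cdot\|$ for the norms of $L^1[0,1)$ and $L^2[0,1)$.

Let $(W_\alpha)_{\alpha\in\mathbf N^k}$ be the Ruelle cascade with parameters $\zeta_1,\dots,\zeta_k$, and let $\alpha\wedge\alpha'$ be the length of the common prefix of $\alpha$ and $\alpha'$. At each vertex take an independent centered Gaussian field $y_i(\alpha)$ with covariance $q_{\alpha\wedge\alpha'}$. For $s\in[0,1]$ set

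$$H_{s,q}(\sigma,\alpha)=\beta\sqrt s\,H_G(\sigma)+\sum_i\sigma_iy_i(\alpha),$$

$$\Phi(s,q)=\frac1NE\log\sum_{\sigma,\alpha}W_\alpha e^{H_{s,q}(\sigma,\alpha)}-\frac{s\beta^2}4-\frac{q_k}2 .$$

We denote by $\nu$ the expectation over the disorder and over independent samples $(\sigma^a,\alpha^a)$, called replicas, from the corresponding Gibbs measure. The array $T$ with entries $r_{ab}=\alpha^a\wedge\alpha^b$ is their *tree*.

To describe $\nu$, define for $h\in\mathbf R^N$

$$X_k(g,h)=\log\sum_\sigma e^{\beta\sqrt sH_G(\sigma)+h\cdot\sigma},\qquad X_{l-1}(g,h)=\frac1{\zeta_l}\log E_\eta\, e^{\zeta_lX_l(g,h+\sqrt{\Delta_l}\eta)},\tag{2.1}$$

where $\eta$ is a standard Gaussian vector. The *branch* is the following random sequence $(g,\eta_0,\dots,\eta_k,\sigma)$. Write $h_l=\sum_{j\le l}\sqrt{\Delta_j}\eta_j$ and $X_l=X_l(g,h_l)$, and let $\mathcal F_l$ be generated by $g,\eta_0,\dots,\eta_l$. The vector $(g,\eta_0)$ is standard Gaussian. Given $\mathcal F_{l-1}$, the vector $\eta_l$ has density $e^{\zeta_l(X_l-X_{l-1})}$ with respect to the standard Gaussian law. Given $\mathcal F_k$, the configuration $\sigma$ has probability $\exp(\beta\sqrt sH_G(\sigma)+h_k\cdot\sigma-X_k)$.

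We use three standard facts (see [5], [16], Chapters 2–4, and [18], Chapters 1 and 14). They remain true if the variances of the couplings, or the paths, vary from site to site.

(C1) Under $\nu$, the tree has the law of $(\lfloor t_{ab}/\delta\rfloor)$, where $-\log t_{ab}$ is the time at which $a$ and $b$ merge in the Bolthausen–Sznitman coalescent. In particular, $r_{12}$ is uniform on $\{0,\dots,k\}$.

(C2) Given the tree, the $\sigma^a$ are the endpoints of copies of the branch. Copies $a$ and $b$ share $g,\eta_0,\dots,\eta_{r_{ab}}$ and continue independently afterwards. Hence, given the tree, the spins at a site without couplings are independent of all other spins.

(C3) Suppose that the covariance of the Hamiltonian depends on a parameter $\theta$. Let $C^{ab}$ be its derivative evaluated at replicas $a,b$, and assume that $C^{ab}$ is bounded and $C^{11}$ is constant. Then the expected logarithm of the partition function has derivative $\frac12\nu_\theta(C^{11}-C^{12})$. For a bounded function $f$ of $\ell$ replicas,

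$$\frac{d}{d\theta}\nu_\theta(f)=\nu_\theta\bigg(f\Big[\sum_{a<b\le\ell}C^{ab}-\ell\sum_{a\le\ell}C^{a,\ell+1}+\frac{\ell(\ell+1)}2C^{\ell+1,\ell+2}\Big]\bigg).$$

For $\ell=2$ the bracket is $\sum e_{ab}C^{ab}$, with $(e_{12},e_{13},e_{23},e_{34})=(1,-2,-2,3)$.

Now consider a single site with path $Q$ and no couplings. Put $\psi(Q)=\Phi(0,Q)$ and

$$c^{ab}=\operatorname{Cov}(\sigma^1\sigma^2,\sigma^a\sigma^b\mid T),\qquad \Gamma(Q)=\sum e_{ab}\,E[(c^{ab})^2].\tag{2.2}$$

In terms of the overlaps $R_{ab}=E[\sigma^a\sigma^b\mid T]$ and $R_{1234}=E[\sigma^1\sigma^2\sigma^3\sigma^4\mid T]$,

$$\Gamma(Q)=E\big[(1-R_{12}^2)^2-4(R_{23}-R_{12}R_{13})^2+3(R_{1234}-R_{12}R_{34})^2\big].\tag{2.3}$$

LEMMA 2.1. *The numbers $\psi(Q)$ and $\Gamma(Q)$ depend only on the step function $Q$, and are Lipschitz for $\|\cdot\|_1$ with universal constants. They therefore extend to all bounded nondecreasing $Q\ge0$. Moreover, $|\Gamma|\le8$.*

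PROOF. Refining the grid inserts levels with zero increment, which do not affect (2.1) or the laws in (C1) and (C2). So we may compare two paths on a common grid. For four sites without couplings, put $u_i^{ab}=\sigma_i^a\sigma_i^b$. By (C2),

$$\Gamma(Q)=\sum e_{ab}\,\nu\big((u_1^{12}-u_2^{12})(u_3^{12}-u_4^{12})u_1^{ab}u_3^{ab}\big).$$

Both Lipschitz bounds now follow from (C3) along the segment between the two paths, because $r_{ab}$ is uniform. Finally, $|c^{ab}|\le1$. $\square$

Let $\mathcal M$ be the set of nondecreasing functions from $[0,1)$ to $[0,1]$. It is compact in $L^1$. The Parisi formula [13, 17], written in terms of quantile functions, states that

$$P(\beta)=\min_{p\in\mathcal M}\mathcal P(p),\qquad \mathcal P(p)=\psi(\beta^2p)+\frac{\beta^2}4\big(1+\|p\|^2\big).\tag{2.4}$$

By Auffinger and Chen [3], the minimizer $p_*$ is unique. The coefficient in (1.2) is

$$\Gamma_\beta:=\Gamma(\beta^2p_*).$$

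**3. Preliminaries.**

3.1. *Notation and assumptions.* We work with a family of finite simple vertex-transitive graphs satisfying the following condition on return probabilities.

ASSUMPTION $(\mathcal R)$. There are an integer $n\ge3$ and a constant $A$ such that $K^{2n}(o,o)\le Az^{-10}$ for every graph in the family.

Constants denoted by $C$ or implicit in $O(\cdot)$ depend only on $\beta$, $n$ and $A$. We set $\gamma=1/(2n-2)\le1/4$.

Let $m_l=E[\sigma\mid\mathcal F_l]$. The *profile* of the model is the path $p=p(s,q)$ given by $p_l=E[m_{l,i}^2]$. It does not depend on $i$, by transitivity, and it belongs to $\mathcal M$ because $(m_l)$ is a martingale. Since $\delta p_l=\nu(\sigma_o^1\sigma_o^21_{\{r_{12}=l\}})$, it is continuous in $(s,q)$ by (C3). For $a\ne b$ define

$$w_i^{ab}=\sigma_i^a\sigma_i^b-p_{r_{ab}},\qquad v^{ab}=Kw^{ab}.$$

We omit the superscript $12$. The entries of these vectors are bounded by $2$, and $v_i^{ab}$ does not involve the spins at $i$. By (C2),

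$$\nu(\chi\, w_i^{ab})=0\quad\text{for every bounded function $\chi$ of the tree.}\tag{3.1}$$

Set $\mu_j=N^{-1}\nu(w\cdot K^jw)$. As $K$ is symmetric, these are the moments of a positive measure on $[-1,1]$ of mass $\mu_0\le1$. Transitivity gives

$$\mu_1=\nu(w_ov_o),\qquad \mu_{2j}=\nu\big((K^jw)_o^2\big).$$

From (C3) and (3.1) we obtain

$$\partial_s\Phi=-\frac{\beta^2}4\big(\|p\|^2+\mu_1\big),\qquad \partial_{q_l}\Phi=-\frac\delta2\,p_l.\tag{3.2}$$

3.2. *Properties of the branch.* Each function $X_l$ is smooth with bounded derivatives of positive order. It is jointly convex in $(g,h)$ by Hölder's inequality. Differentiating (2.1) gives $\nabla_hX_l=m_l$. Put

$$B_l=\nabla_h^2X_l,\qquad \xi_l=\eta_l-\zeta_l\sqrt{\Delta_l}\,m_l.$$

For $l\ge1$, the vector $-\xi_l$ is the gradient of the logarithm of the conditional Lebesgue density of $\eta_l$. Integration by parts therefore gives

$$E[\xi_l\mid\mathcal F_{l-1}]=0,\qquad E[\xi_l\xi_l^*\mid\mathcal F_{l-1}]=I-\zeta_l\Delta_lE[B_l\mid\mathcal F_{l-1}].\tag{3.3}$$

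PROPOSITION 3.1. *Suppose that all increments of $q$ are at least $\delta^2$. For every probability vector $\rho$ on the vertices, with Euclidean norm $|\rho|$,*

$$\nu\big((\rho\cdot w)^2\big)\le6\delta^{-4}|\rho|^2+6\delta.$$

This is a version of Proposition 3.1 of [15], which concerns an affine path. The method is that of [6, 15] and the earlier work credited there. Since we need arbitrary paths, a proof is given in the Appendix.

**4. Expansion of the local error.** In this section and the next we assume $(\mathcal R)$ and $z\ge8$, and we take $\delta=z^{-2}$. Fix $s\in[0,1]$ and a path $q$ whose increments are at least $\delta^2$. Write $\tau=s\beta^2$ and $Q=q+\tau p$. Proposition 3.1 with $\rho=K^n(o,\cdot)$ gives

$$\mu_{2n}\le6(A+1)z^{-2}.\tag{4.1}$$

THEOREM 4.1. *Uniformly in such $s$ and $q$,*

$$\mu_1=\frac{\tau}{z}\,\Gamma(Q)+O(z^{-1-\gamma}).$$

The proof rests on a one-site cavity interpolation of the kind used in [18]. Let $\tilde p$ and $c^{ab}$ be the profile and the covariances (2.2) of a single site with path $Q$. Put $d^{ab}=\tilde p_{r_{ab}}-p_{r_{ab}}$.

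LEMMA 4.2. *Let $i$ be a vertex. Let $f$ be a bounded function of the tree and the spins of the first $\ell$ replicas that does not involve the spins at $i$.*

(i) *If $\ell=4$ and $a<b\le4$, then*
$$\big|\nu((w_i^{ab}-d^{ab})f)\big|\le C\sqrt{\mu_2\,\nu(f^2)}.$$

(ii) *If $\ell=2$, then*
$$\nu((w_i-d)f)=\tau\sum e_{ab}\,\nu(c^{ab}v_i^{ab}f)+O\Big(\sum_{a<b\le6}\nu\big(|f|(v_i^{ab})^2\big)\Big).$$

(iii) *For $a<b\le4$,*
$$\nu(c^{ab}w_i^{ab}w_i)=E[(c^{ab})^2]+O\big(\sqrt{\mu_2}+\nu(|d|)\big).$$

PROOF. For $\theta\in[0,1]$, multiply the couplings at $i$ by $\sqrt\theta$ and add $\sqrt{(1-\theta)\tau}\,\sigma_iy'(\alpha)$ to the Hamiltonian. Here $y'$ is an independent Gaussian field with covariance $p_{\alpha\wedge\alpha'}$. Call the resulting expectation $\nu_\theta$, so that $\nu_1=\nu$. The definitions of $p$, $w$ and $v$ are kept fixed.

In (C3) we have $C^{ab}=\tau\sigma_i^a\sigma_i^bv_i^{ab}$ for $a\ne b$, and $C^{11}=\tau(1-p_k)$. Since $|C^{ab}|\le2\beta^2$, Gronwall's lemma gives $\nu_\theta(F)\le C\nu(F)$ for nonnegative functions $F$ of at most six replicas. Consequently, for $F$ depending on at most four replicas,

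$$|\nu(F)-\nu_0(F)|\le C\sum_{a<b\le6}\nu\big(|F|\,|v_i^{ab}|\big).\tag{4.2}$$

Under $\nu_0$ and given the tree, the spins at $i$ are independent of the others and have the one-site law with path $Q$. Thus $\nu_0((w_i^{ab}-d^{ab})f)=0$, and (i) follows from (4.2) and the Cauchy–Schwarz inequality. Similarly,
$$\nu_0(c^{ab}w_i^{ab}w_i)=E[c^{ab}(c^{ab}+d^{ab}d)],$$
which gives (iii).

For (ii), the function $\theta\mapsto\nu_\theta((w_i-d)f)$ vanishes at $0$. Its derivative there is $\tau\sum e_{ab}\nu_0(c^{ab}v_i^{ab}f)$. Two applications of (C3) bound its second derivative by the stated remainder. By (4.2), replacing $\nu_0$ with $\nu$ in the first derivative causes an error of the same form. $\square$

LEMMA 4.3. *We have*
$$\mu_2\le C/z,\qquad \sqrt{\mu_2\mu_4}\le Cz^{-1-\gamma},\qquad \nu(|d|)\le C/z.$$
*Moreover, if $\chi$ is a function of the tree of four replicas with $|\chi|\le1$, then for $a<b\le4$,*

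$$\nu(\chi v_o^{ab}v_o)=\frac1z\,\nu(\chi w_o^{ab}w_o)+O(z^{-1-\gamma}).\tag{4.3}$$

PROOF. By transitivity and the symmetry of $K$,
$$\nu(\chi v_o^{ab}v_o)=\nu\big(\chi w_o^{ab}(K^2w)_o\big).$$
Since $K^2(o,o)=1/z$, we can write $(K^2w)_o=w_o/z+f$, where $f$ is a linear combination of the $w_j$ with $j\ne o$. We have $\nu(f^2)^{1/2}\le\sqrt{\mu_4}+1/z$, and $\nu(\chi d^{ab}f)=0$ by (3.1). Lemma 4.2(i), applied to $\chi f$, yields

$$\Big|\nu(\chi v_o^{ab}v_o)-\frac1z\nu(\chi w_o^{ab}w_o)\Big|\le C\sqrt{\mu_2}\Big(\sqrt{\mu_4}+\frac1z\Big).\tag{4.4}$$

Taking $\chi=1$ and $ab=12$, we deduce that $\mu_2\le C/z+C\mu_4$.

For every $\varepsilon>0$ and real $\lambda$ we have $\lambda^4\le\varepsilon\lambda^2+\varepsilon^{2-n}\lambda^{2n}$. Hence $\mu_4\le\varepsilon\mu_2+\varepsilon^{2-n}\mu_{2n}$. Choosing a small constant $\varepsilon$ and using (4.1), we get $\mu_2\le C/z$. Hölder's inequality then gives

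$$\mu_4\le\mu_2^{(n-2)/(n-1)}\mu_{2n}^{1/(n-1)}\le Cz^{-1-2\gamma}.$$

This proves the second bound, and (4.3) follows from (4.4).

Finally, take $f=\operatorname{sign}d$ in Lemma 4.2(ii). The terms that are linear in $w$ or $v$ vanish by (3.1), which leaves $\nu(|d|)\le C\mu_2$. $\square$

These bounds already imply $\mu_1=O(1/z)$. To identify the coefficient, we must also show that rare large values of $v_o$ do not contribute. We do this by computing its second moment with and without truncation.

LEMMA 4.4. *We have $\nu(|v_o|^3)\le Cz^{-1-\gamma}$.*

PROOF. Let $\varepsilon=z^{-1/3}$ and $\phi(x)=\max(-\varepsilon,\min(x,\varepsilon))$. Then
$$\nu(v_o\phi(v_o))=\frac1z\sum_{j\sim o}\nu(w_j\phi(v_o)).$$
For $j\sim o$, the variable $f_j=\phi(v_o-w_j/z)$ does not involve the spins at $j$. The difference $\phi(v_o)-f_j$ is bounded by $2/z$. It equals $w_j/z$ when $|v_o|\le\varepsilon/2$, because $2/z\le\varepsilon/2$. By Chebyshev's inequality,

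$$\nu\big(w_j(\phi(v_o)-f_j)\big)=\frac{\mu_0}z+O\Big(\frac{\mu_2}{z\varepsilon^2}\Big)=\frac{\mu_0}z+O(z^{-4/3}).$$

Apply Lemma 4.2(ii) at the vertex $j$ with $f=f_j$. Both $\nu(df_j)$ and the remainder are $O(\varepsilon/z)$, by Lemma 4.3. Replacing $f_j$ with $\phi(v_o)$ in the main term costs $O(\sqrt{\mu_2}/z)$. Hence

$$\nu(w_jf_j)=\tau\sum e_{ab}\,\nu\big(c^{ab}v_j^{ab}\phi(v_o)\big)+O(z^{-4/3}).$$

Averaging over $j\sim o$ turns $v_j^{ab}$ into $(K^2w^{ab})_o$. Since $|\phi(v_o)|\le|v_o|$, the averaged main term is $O(\sqrt{\mu_4\mu_2})$. We conclude that

$$\nu(v_o\phi(v_o))=\mu_0/z+O(z^{-1-\gamma}).$$

By (4.3), $\nu(v_o^2)$ has the same expansion, so $\nu(v_o(v_o-\phi(v_o)))=O(z^{-1-\gamma})$. The lemma now follows from the inequality
$$|x|^3\le2\varepsilon x^2+4x(x-\phi(x)),\qquad |x|\le2.\qquad\square$$

PROOF OF THEOREM 4.1. Take $i=o$ and $f=v_o$ in Lemma 4.2(ii). We have $\nu(dv_o)=0$ by (3.1), and Hölder's inequality bounds the remainder by $C\nu(|v_o|^3)$. Lemma 4.4 and (4.3) give

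$$\mu_1=\tau\sum e_{ab}\,\nu(c^{ab}v_o^{ab}v_o)+O(z^{-1-\gamma})=\frac\tau z\sum e_{ab}\,\nu(c^{ab}w_o^{ab}w_o)+O(z^{-1-\gamma}).$$

By Lemmas 4.2(iii) and 4.3, the last sum equals $\Gamma(Q)+O(z^{-1/2})$. $\square$

**5. Rate of convergence.** We now integrate the local error.

THEOREM 5.1. *Assume $(\mathcal R)$. Then $|F_G(\beta)-P(\beta)|\le C/z$.*

Both inequalities come from one identity. Let $s\mapsto\pi_s$ be a continuous family of paths in $\mathcal M$, and put $\bar\pi=\int_0^1\pi_s\,ds$. Define

$$q(s)=q^\circ+\beta^2\int_s^1\pi_t\,dt,\qquad q^\circ_l=(l+1)\delta^2.\tag{5.1}$$

All increments of $q(s)$ are at least $\delta^2$, so Theorem 4.1 applies. We write $p_s$ and $\mu_1(s)$ for the values of $p$ and $\mu_1$ at $(s,q(s))$.

LEMMA 5.2. *For every such family,*

$$F_G(\beta)=\mathcal P(\bar\pi)+\frac{\beta^2}4\int_0^1\big(\|\pi_s-\bar\pi\|^2-\|p_s-\pi_s\|^2-\mu_1(s)\big)\,ds+O(z^{-2}).$$

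PROOF. By (3.2),

$$\frac d{ds}\Phi(s,q(s))=\frac{\beta^2}4\big(\|\pi_s\|^2-\|p_s-\pi_s\|^2-\mu_1(s)\big).$$

Since $q^\circ\le\delta$, (3.2) also gives
$$\Phi(1,q(1))=F_G(\beta)-\beta^2/4+O(\delta),\qquad \Phi(0,q(0))=\psi(\beta^2\bar\pi)+O(\delta).$$
Integrate in $s$ and use $\int\|\pi_s\|^2ds=\|\bar\pi\|^2+\int\|\pi_s-\bar\pi\|^2ds$. $\square$

PROOF OF THEOREM 5.1. We make two choices of $(\pi_s)$.

(a) *Constant family.* Let $\pi_s=\bar\pi$ be the path with entries $p_*(l\delta)$. Then $\|\bar\pi-p_*\|_1\le\delta$, and Lemmas 2.1 and 5.2 give

$$F_G(\beta)=P(\beta)-\frac{\beta^2}4\int_0^1\big(\|p_s-\bar\pi\|^2+\mu_1(s)\big)\,ds+O(z^{-2}).\tag{5.2}$$

(b) *Adaptive family.* Consider the differential equation
$$q'(s)=-\beta^2p(s,q(s)),\qquad q(1)=q^\circ.$$
Regard the right-hand side as a function of the increments of $q$, extended to $\mathbf R^{k+1}$ by taking positive parts. It is bounded and continuous, so Peano's theorem gives a solution on $[0,1]$. The increments of this solution can only grow as $s$ decreases, because $p$ is a path. Thus (5.1) holds with $\pi_s=p_s$, and

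$$F_G(\beta)=\mathcal P(\bar\pi)+\frac{\beta^2}4\int_0^1\big(\|p_s-\bar\pi\|^2-\mu_1(s)\big)\,ds+O(z^{-2}).\tag{5.3}$$

In both cases $|\mu_1(s)|\le C/z$ by Theorem 4.1. The upper bound follows from (5.2). The lower bound follows from (5.3), since $\mathcal P(\bar\pi)\ge P(\beta)$. $\square$

The two bounds together force both families to approach the Parisi solution. This identifies the leading term.

THEOREM 5.3. *Assume $(\mathcal R)$. Along every sequence of graphs in the family with $z\to\infty$,*

$$F_G(\beta)=P(\beta)-\frac{\beta^4\,\Gamma_\beta}{8z}+o\Big(\frac1z\Big).$$

PROOF. Insert Theorem 5.1 into (5.2) and (5.3). For each of the two families we obtain

$$\mathcal P(\bar\pi)\le P(\beta)+\frac Cz,\qquad \int_0^1\big(\|p_s-\bar\pi\|^2+\|\pi_s-\bar\pi\|^2\big)\,ds\le\frac Cz.$$

The functional $\mathcal P$ is continuous on the compact set $\mathcal M$ and has a unique minimizer, so $\|\bar\pi-p_*\|_1\to0$. The path
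$$Q_s=q^\circ+\beta^2\int_s^1\pi_t\,dt+s\beta^2p_s$$
therefore satisfies $\int_0^1\|Q_s-\beta^2p_*\|_1\,ds\to0$. By Theorem 4.1 and Lemma 2.1, for both families,

$$z\int_0^1\mu_1(s)\,ds=\beta^2\int_0^1s\,\Gamma(Q_s)\,ds+O(z^{-\gamma})\longrightarrow\frac{\beta^2\Gamma_\beta}2.$$

Now (5.2) shows that the upper limit of $z(F_G(\beta)-P(\beta))$ is at most $-\beta^4\Gamma_\beta/8$. By (5.3), its lower limit is at least the same number. $\square$

**6. Positivity of the leading coefficient.** The terms of (2.3) have different signs, so a separate argument is needed to exclude cancellation.

THEOREM 6.1. *For every $\beta>0$, we have $\Gamma_\beta\ge e^{-8(\beta+\beta^2)}$.*

In this section we consider a single site with a path $Q\le\beta^2$, on an arbitrary grid. We index its branch and its profile by $x\in[0,1)$: the symbols $h_x$, $m_x$ and $p_x$ denote the values at level $\lfloor x/\delta\rfloor$.

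LEMMA 6.2. *For $x\le\min(y,y')$,*
$$E\big[E(m_y^2\mid h_x)\,E(m_{y'}^2\mid h_x)\big]\ge p_yp_{y'}.$$
*For $x\le y\le y'$,*
$$E[m_xm_ym_{y'}^2]\ge p_xp_{y'}.$$

PROOF. Each $X_l$ is even and convex, so $m_x$ is an odd nondecreasing function of $h_x$. The field is a symmetric Markov chain. Its nontrivial transition densities have the form $a(h)b(h')e^{hh'/\Delta}$, with $a$ and $b$ even.

The absolute value of the field is then a Markov chain with transition density proportional to $b(h')\cosh(hh'/\Delta)$. This kernel has a monotone likelihood ratio on $[0,\infty)^2$, because the mixed derivative of $\log\cosh(hh'/\Delta)$ is nonnegative there. Hence $E(m_y^2\mid h_x)$ is a nondecreasing function of $|h_x|$. Two nondecreasing functions of the same variable have nonnegative covariance, which proves the first inequality.

The reversed chain also has a monotone likelihood ratio, so $E(m_x\mid h_y)$ is odd and nondecreasing in $h_y$. Thus $m_yE(m_x\mid h_y)$ is nondecreasing in $|h_y|$, and its mean is $E[m_xm_y]=p_x$. The Markov property gives
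$$E[m_xm_ym_{y'}^2]=E\big[m_yE(m_x\mid h_y)\,E(m_{y'}^2\mid h_y)\big],$$
and the same covariance inequality applies. $\square$

PROOF OF THEOREM 6.1. By Lemma 2.1, it suffices to prove the bound for $\Gamma(Q)$.

In the Bolthausen–Sznitman coalescent, a given set of $j$ out of $b$ blocks merges at rate $(j-2)!(b-j)!/(b-1)!$, and the total rate is $b-1$ (see [5]). Multiply these rates and substitute $x=e^{-t}$. A labeled genealogy of $\ell$ replicas, whose internal vertices $u$ have $j_u$ children and levels $x_u$, then has density

$$\frac1{(\ell-1)!}\prod_u(j_u-2)!\,x_u^{j_u-2}\,dx_u.\tag{6.1}$$

Levels increase away from the root. For two and three replicas this gives

$$E[(c^{12})^2]=\int_0^1(1-p_x^2)^2dx,$$

$$4E[(c^{13})^2]=2\iint_{x<y}\big[(p_y-p_x^2)^2+2p_x^2(1-p_y)^2\big]dx\,dy+2\int_0^1xp_x^2(1-p_x)^2dx.$$

By exchangeability, $3E[(c^{34})^2]$ is the expected sum of $(R_{1234}-R_{ab}R_{cd})^2$ over the three pairings of four replicas. We keep only the following genealogies. In each we keep only the pairings $13|24$ and $14|23$, for which the products of overlaps are equal. The inequalities come from Lemma 6.2.

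- The root, at level $x$, has children $\{1,2\}$ and $\{3,4\}$, which split at $y$ and $y'$. There are 3 labelings, and $R_{1234}\ge p_yp_{y'}\ge p_x^2=R_{13}R_{24}$.
- Replica 1 separates at $x$, replica 2 at $y$, and replicas 3 and 4 at $y'$. There are 12 labelings, and $R_{1234}\ge p_xp_{y'}\ge p_xp_y=R_{13}R_{24}$.
- The root, at level $x$, has children $\{1\}$, $\{2\}$ and $\{3,4\}$, and the last splits at $y$. There are 6 labelings, and $R_{1234}\ge p_xp_y\ge p_x^2=R_{13}R_{24}$.

Using (6.1), we obtain

$$3E[(c^{34})^2]\ge\iiint_{x<y,\;x<y'}(p_yp_{y'}-p_x^2)^2+4\iiint_{x<y<y'}p_x^2(p_{y'}-p_y)^2+2\iint_{x<y}xp_x^2(p_y-p_x)^2.$$

Put $J_1=1-\int_x^1p_y\,dy$ and $J_2=1-\int_x^1p_y^2\,dy$, and abbreviate $p=p_x$. Expanding the squares and integrating in $y$ and $y'$ gives

$$\Gamma(Q)\ge\int_0^1\big(J_2^2+2xp^2J_2-6p^2J_1^2+4xp^3J_1-x^2p^4\big)\,dx.\tag{6.2}$$

Define

$$\lambda=J_1-xp,\qquad \omega=J_2-2pJ_1+xp^2,\qquad \Theta=xJ_1^2-x^2J_2.$$

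Since $J_1'=p$ and $J_2'=p^2$, we have $\Theta'=\lambda^2-2x\omega$. The integrand in (6.2) equals

$$\omega^2+4p\lambda\omega-2p^2\Theta'.$$

We bound the three terms. Let $\hat p$ be the largest value of the profile. Then $\lambda\ge x(1-p)\ge0$, and

$$\omega=(1-p)^2-\int_x^1(p_y-p)^2dy\ge(1-p)^2-(\hat p-p)^2\ge(1-\hat p)^2.$$

With $U=\int_x^1(1-p_y)\,dy$ we have $J_1=x+U$ and $J_2\le x+2U$, so $\Theta\ge0$. Also $\Theta(0)=\Theta(1)=0$. Integration by parts gives $-\int p^2\Theta'dx=\int\Theta\,d(p^2)\ge0$. Therefore $\Gamma(Q)\ge(1-\hat p)^4$.

It remains to bound $\hat p$. The final field is
$$h=\sum_l\sqrt{\Delta_l}\,\xi_l+\sum_l\zeta_l\Delta_lm_l.$$
By (3.3) the first sum has second moment at most $\beta^2$, and the second sum is bounded by $\beta^2$. Jensen's inequality gives

$$1-\hat p=E[\cosh^{-2}h]\ge e^{-2E|h|}\ge e^{-2(\beta+\beta^2)}.\qquad\square$$

**7. Applications.**

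7.1. *The hypercubic lattice.* Only Assumption $(\mathcal R)$ has to be checked.

THEOREM 7.1. *For every $\beta>0$,*

$$\lim_{D\to\infty}\ \sup_{L\ge3}\ \Big|D\big(P(\beta)-F_{D,L}(\beta)\big)-\frac{\beta^4\Gamma_\beta}{16}\Big|=0,$$

*and $\Gamma_\beta>0$. In particular, (1.2) holds for the infinite-volume free energy on $\mathbf Z^D$.*

PROOF. A closed walk on the torus cannot move in a coordinate exactly once. A closed walk of 20 steps therefore uses at most 10 coordinates. For $D\ge10$ this gives
$$K^{20}(o,o)\le\binom D{10}\Big(\frac{10}D\Big)^{20}\le10^{20}D^{-10}.$$
Since $z=2D$, Assumption $(\mathcal R)$ holds with $n=10$, uniformly in $L$. Apply Theorem 5.3 to an arbitrary sequence $L=L(D)$, and use Theorem 6.1. The infinite-volume free energy is the limit of $F_{D,L}$ as $L\to\infty$ (see [9]). $\square$

EXAMPLE 7.2. The same count applies to the hypercube $\{0,1\}^D$, where $z=D$. Its free energy is $P(\beta)-\beta^4\Gamma_\beta/(8D)+o(1/D)$.

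EXAMPLE 7.3. For $\beta\le1$ we have $P(\beta)=\log2+\beta^2/4=\mathcal P(0)$ by [1]. Hence $p_*=0$ and $\Gamma_\beta=1$. The correction $-\beta^4/(8z)$ matches the one-sided bound (1.9) of [15], where the free energy has the opposite sign.

7.2. *Non-Gaussian couplings.* The rate extends to other coupling laws, including symmetric $\pm1$ couplings, by the usual replacement argument (compare [8]).

COROLLARY 7.4. *Replace the $g_{ij}$ by independent copies of a variable $J$ with $EJ=EJ^3=0$, $EJ^2=1$ and $EJ^4<\infty$. The resulting free energy on the torus is within $C(\beta,EJ^4)/D$ of $P(\beta)$, uniformly in $L\ge3$.*

PROOF. The fourth derivative of the logarithm of the partition function in one coupling is $-2\beta^4z^{-2}(1-M^2)(1-3M^2)$, where $M\in[-1,1]$ is the Gibbs mean of the corresponding product of spins. Its absolute value is at most $2\beta^4z^{-2}$. Replace the $Nz/2$ couplings one at a time. By Taylor's formula, the free energy changes by at most $\beta^4(EJ^4+3)/(24z)$. For $D\ge10$, apply Theorem 5.1. For smaller $D$, use that $F_{D,L}(\beta)$ and $P(\beta)$ both lie in $[\log2,\log2+\beta^2/4]$. $\square$

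*Final comment*: Our constants are not uniform as $\beta\to\infty$, so the results do not give the rate $1/D$ for the ground state energy. The proof of Proposition 3.1 uses the invariance of the disorder under spin flips, and for this reason we do not treat a deterministic external field.

## APPENDIX

We prove Proposition 3.1. Set
$$\Sigma_l=\operatorname{Cov}(\sigma\mid\mathcal F_l),\qquad S_l=\operatorname{Cov}(m_{l+1}\mid\mathcal F_l),\qquad Z_l=\sum_i\rho_i(S_l)_{ii}.$$
Then $0\le Z_l\le1$ and $EZ_l=p_{l+1}-p_l$.

LEMMA A.1. *For $l<k$, we have $\Sigma_l\le\delta^{-4}I+S_l$ as quadratic forms.*

PROOF. Differentiating (2.1) twice, and decomposing the covariance, we get

$$B_l=E[B_{l+1}\mid\mathcal F_l]+\zeta_{l+1}S_l,\qquad \Sigma_l=E[\Sigma_{l+1}\mid\mathcal F_l]+S_l.$$

Since $B_k=\Sigma_k$, backward induction shows that $B_l\ge\delta\Sigma_l$. The matrix in (3.3) is nonnegative, so
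$$E[B_{l+1}\mid\mathcal F_l]\le(\zeta_{l+1}\Delta_{l+1})^{-1}I\le\delta^{-3}I.$$
Hence $E[\Sigma_{l+1}\mid\mathcal F_l]\le\delta^{-4}I$. $\square$

LEMMA A.2. *For $l\le k-2$,*
$$\operatorname{Var}\Big(\sum_i\rho_im_{l,i}^2\Big)\le4\delta^{-4}|\rho|^2+2EZ_l.$$

PROOF. With respect to the product of standard Gaussian measure and counting measure, the branch has density

$$\exp\Big(\beta\sqrt sH_G(\sigma)+h_k\cdot\sigma-\delta\sum_{j=0}^kX_j\Big).\tag{A.1}$$

Each $X_j$ is convex, and is unchanged when $g_{ii'}$ and $\eta_{t,i}$ are multiplied by $\sigma_i\sigma_{i'}$ and $\sigma_i$, respectively. The vector with entries $g_{ii'}\sigma_i\sigma_{i'}$ and $\eta_{t,i}\sigma_i$ is therefore independent of $\sigma$. Its density with respect to standard Gaussian measure is log-concave. For such a law, the Brascamp–Lieb inequality [7] gives $\operatorname{Var}f\le E|\nabla f|^2$. In particular,

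$$Y=\sum_i\rho_i\sigma_i\Big(\frac{\eta_{l+2,i}}{\sqrt{\Delta_{l+2}}}-\frac{\eta_{l+1,i}}{\sqrt{\Delta_{l+1}}}\Big)\quad\text{satisfies}\quad\operatorname{Var}Y\le2\delta^{-2}|\rho|^2.$$

For $l<t\le k$, Gaussian integration by parts in (A.1) gives

$$E[\sigma_i\eta_{t,i}\mid\mathcal F_l]=\sqrt{\Delta_t}\Big(1-\delta\sum_{j=t}^kE[m_{j,i}^2\mid\mathcal F_l]\Big).$$

It follows that

$$E[Y\mid\mathcal F_l]=\delta\sum_i\rho_iE[m_{l+1,i}^2\mid\mathcal F_l]=\delta\Big(\sum_i\rho_im_{l,i}^2+Z_l\Big).$$

The variance in the statement is thus at most $2\delta^{-2}\operatorname{Var}Y+2EZ_l^2$, and $Z_l^2\le Z_l$. $\square$

PROOF OF PROPOSITION 3.1. Condition on $r_{12}=l\le k-2$. By (C2), $\sigma^1$ and $\sigma^2$ are independent given $\mathcal F_l$. The variable $V=\sum_i\rho_i\sigma_i^1\sigma_i^2$ has conditional mean $\sum_i\rho_im_{l,i}^2$ and mean $p_l$, and $\rho\cdot w=V-p_l$.

Let $u$ be the vector with entries $\rho_i\sigma_i^2$. As $S_l$ is nonnegative definite,
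$$u\cdot S_lu\le\Big(\sum_i\rho_i\sqrt{(S_l)_{ii}}\Big)^2\le Z_l.$$
The Efron–Stein inequality and Lemma A.1 give

$$\operatorname{Var}(V\mid\mathcal F_l)\le2E[u\cdot\Sigma_lu\mid\mathcal F_l]\le2\delta^{-4}|\rho|^2+2Z_l.$$

Together with Lemma A.2, this shows that
$$\operatorname{Var}V\le6\delta^{-4}|\rho|^2+4(p_{l+1}-p_l).$$
For $l=k-1$ and $l=k$ we use $\operatorname{Var}V\le1$. Each level has probability $\delta$, and the increments of $p$ sum to at most $1$. Summing over $l$ gives the stated bound. $\square$
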